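\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Exceptional loci of symplectic resolutions and Mukai flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, along the general fiber of any exceptional component of codimension $c\ge2$, a symplectic resolution is the product of $T^*\Pp^c$ and a smooth germ. In particular, symplectic flops are generically Mukai flops in every dimension.
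\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties in this paper are quasi-projective and defined over $\Cc$. Fibers and exceptional loci carry their reduced structure.

A \emph{symplectic resolution} is a projective birational morphism $\pi:X\to Y$ from a smooth symplectic variety to a normal variety. Examples include the birational contractions of projective hyperk\"ahler manifolds and the Springer resolutions. The basic one without exceptional divisors is
$$\mu_c:T^*\Pp^c\to\{A\in\mathfrak{sl}_{c+1}\mid\operatorname{rank}A\le1\},\qquad c\ge2.$$
It contracts the zero section, and its flop is Mukai's elementary transformation \cite{Muk84}. It has long been expected that $\mu_c$ is the generic local model of every small symplectic contraction. For the role of this expectation in the birational geometry of hyperk\"ahler manifolds, see \cite{BHL03,HY02}.

The characterization of projective space by Cho, Miyaoka, and Shepherd-Barron \cite{CMSB02} shows that the components of the relevant fibers have \emph{normalization} $\Pp^c$; see also \cite{Wie03}. The difficulty is to show that the components themselves are normal. Wierzba and Wi\'sniewski \cite{WW03} did this in dimension four, by an argument specific to two-dimensional fibers. For an isolated singularity of a projective variety, the conclusion is stated in all dimensions in \cite[Theorem 8.3]{CMSB02}, but we know of no complete proof of the normality in dimension six or more. We do not use that statement.

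Our main result holds in every dimension. It assumes neither that the singularities are isolated nor that $\pi$ is small.

\begin{thm}\label{thm:main}
Let $\pi:X\to Y$ be a symplectic resolution and $E$ an irreducible component of $\Exc(\pi)$ of codimension $c\ge2$. Then $\pi(E)$ is the closure of a symplectic leaf $S$ of codimension $2c$, and the following holds for every $y\in S$.
\begin{enumerate}
\item $E\cap\pi^{-1}(y)$ is a disjoint union of copies of $\Pp^c$.
\item The analytic germ of $(X,E)$ along each copy is isomorphic to the germ of
$$\left(T^*\Pp^c\times\Cc^{\dim S},\ \Pp^c\times\Cc^{\dim S}\right)$$
along $\Pp^c\times\{0\}$.
\end{enumerate}
\end{thm}

The assumption $c\ge2$ is necessary, as Du Val singularities show. We record two consequences.

\begin{cor}\label{cor:sing}
Let $\pi:X\to Y$ be a symplectic resolution and $S$ a symplectic leaf of codimension $2c\ge4$ which is open in $\Sing Y$. Then over a neighborhood of any point of $S$, the morphism $\pi$ is analytically isomorphic to $\mu_c\times\mathrm{id}_{\Cc^{\dim S}}$.

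In particular, the only isolated singularity of dimension $2c\ge4$ with a symplectic resolution is the closure of the minimal nilpotent orbit of $\mathfrak{sl}_{c+1}$.
\end{cor}

\begin{cor}\label{cor:flop}
Any birational map between smooth projective symplectic varieties is a composition of flops $X_i\to Y_i\leftarrow X_{i+1}$ between smooth projective symplectic varieties, each of which is a Mukai flop over a neighborhood of a dense open subset of $\Sing Y_i$.
\end{cor}

The main new ingredient is the following statement, which applies to every fiber of every symplectic resolution.

\begin{thm}\label{thm:ram}
Let $\pi:X\to Y$ be a symplectic resolution with $\dim X=2n$, and $y\in Y$ a closed point. Let $\nu_i:P_i\to X$, $1\le i\le r$, be the normalizations of the $n$-dimensional irreducible components of $\pi^{-1}(y)$. Let $R_i$ be the sum of the prime divisors on $P_i$ at whose general points $\nu_i$ is not an immersion. Then
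$$\dim_\Cc\left(R^n\pi_*\Omega^n_X\right)_y=r\quad\text{and}\quad h^0\left(P_i,\Oo_{P_i}(R_i)\right)=1\ \text{ for every }i.$$
\end{thm}

\medskip

\noindent\textbf{Sketch of the proof.}
After taking a transversal slice, we may assume that $E$ is contracted to a point and that $\dim X=2n$. The normalization of $E$ gives a map $\nu:\Pp^n\to X$, and we must show that $\nu$ is an embedding.

The first step excludes ramification along a divisor $R$. Every $n$-form on $X$ would vanish along $R$ after pulling back, so $R^n\pi_*\Omega^n_X$ would surject onto the large space $H^n(\Pp^n,\omega_{\Pp^n}(-R))$. But the symplectic form and a vanishing theorem force $R^n\pi_*\Omega^n_X$ to be purely topological. This is Theorem \ref{thm:ram}.

The second step excludes ramification in higher codimension. The space $\Hom(\Pp^1,X)$ is a local complete intersection at the image of any line meeting a suitable dense open subset of $\Pp^n$. It is generically reduced by the first step, and its reduction is smooth. So it is smooth, and its tangent space shows that $\nu$ is an immersion along the whole line. This is Theorem \ref{thm:imm}.

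The last step excludes double points. There are only finitely many, since the normal bundle of $\nu$ is negative. Given one, we separate its two branches everywhere else and flop one of them. A line in the other branch then has too few deformations. This is Theorem \ref{thm:emb}.

\medskip

\noindent\textbf{Structure of the paper.}
Section \ref{sec:pre} collects the tools we need. Section \ref{sec:ram} proves Theorem \ref{thm:ram}. Sections \ref{sec:imm} and \ref{sec:emb} treat exceptional components that are contracted to points. Section \ref{sec:main} deduces Theorem \ref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:pre}

\subsection{Symplectic resolutions}
Let $\pi:X\to Y$ be a symplectic resolution with $\dim X=2n$ and symplectic form $\sigma$. Write $X_y:=\pi^{-1}(y)$. The fibers are connected, and $\Exc(\pi)=\pi^{-1}(\Sing Y)$ is the union of those of positive dimension. If $Y$ is affine, then every compact analytic curve in $X$ lies in $\Exc(\pi)$. The form $\sigma$ induces a Poisson bracket on $\Oo_Y=\pi_*\Oo_X$.

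\begin{thm}\label{thm:known}
With the above notation, the following hold.
\begin{enumerate}
\item \textup{(\cite{Nam01,Wie03,Kal06})} $\pi$ is semismall, that is, $\dim X\times_YX=2n$. In particular, every fiber has dimension at most $n$.
\item \textup{(\cite[Theorem 2.3]{Kal06})} The iterated singular loci stratify $Y$ into finitely many smooth connected locally closed Poisson subvarieties, on each of which the bracket is nondegenerate. They are called the \emph{symplectic leaves}.
\item \textup{(\cite{Kaw91})} Every irreducible component of $\Exc(\pi)$ is covered by rational curves that are contracted by $\pi$.
\end{enumerate}
\end{thm}

The next lemma is known (see \cite{Kal03,Kal06}). We recall how it follows from Saito's theory.

\begin{lem}\label{lem:van}
We have $R^q\pi_*\Omega^p_X=0$ if $p+q>2n$ or if $q>p$.
\end{lem}
\begin{proof}
We may assume that $Y$ is closed in an affine space. Since $\pi$ is semismall, $R\pi_*\Qq_X[2n]$ is perverse, so it underlies a single Hodge module $M$. By Saito's strictness theorem \cite{Sai88},
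$$R\pi_*\Omega^p_X[2n-p]\cong\operatorname{Gr}^F_{-p}\operatorname{DR}(M),$$
and the right hand side lives in degrees $\le0$. This gives the case $p+q>2n$. Now let $q>p$. If $p\ge n$, then $p+q>2n$. If $p<n$, then wedging with $\sigma^{n-p}$ gives $\Omega^p_X\cong\Omega_X^{2n-p}$, and $(2n-p)+q>2n$.
\end{proof}

By GAGA, Lemma \ref{lem:van} also holds for the analytic direct images. For a closed point $y\in Y$, the holomorphic Poincar\'e lemma gives a spectral sequence of analytic stalks
\begin{equation}\label{eq:ss}
E_1^{p,q}=\left(R^q\pi_*\Omega_X^p\right)_y\Longrightarrow H^{p+q}(X_y,\Cc).
\end{equation}

\begin{lem}[cf.\ \cite{Kal06}]\label{lem:exact}
On some analytic neighborhood of $X_y$, there is a holomorphic $1$-form $\lambda$ with $\sigma=d\lambda$.
\end{lem}
\begin{proof}
Since $R^2\pi_*\Oo_X=0$, the exponential sequence shows that every class in $H^2(X_y,\Zz)$ is the first Chern class of a line bundle. A numerically trivial line bundle on a projective scheme has torsion first Chern class. Hence a class in $H^2(X_y,\Qq)$ vanishes if it has degree zero on every curve, and the same follows for $H^2(X_y,\Cc)$. Thus the class of $\sigma$ vanishes in $E_\infty^{2,0}\subseteq H^2(X_y,\Cc)$. As $E_1^{0,1}=0$, we have $E_\infty^{2,0}=E_2^{2,0}$, so $\sigma\in d(E_1^{1,0})$.
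\end{proof}

\subsection{Rational curves}
The dimension estimate in the next lemma goes back to Ran's work on semiregularity \cite{Ran95}. We need to count equations, and to do so on noncompact manifolds, so we include a proof.

\begin{lem}\label{lem:def}
Let $W$ be a complex manifold of dimension $2n$ with a holomorphic symplectic form $\sigma=d\lambda$, where $\lambda$ is holomorphic. Let $f:\Pp^1\to W$ be a nonconstant holomorphic map. Then $\dim_{[f]}\Hom(\Pp^1,W)\ge2n+1$. If equality holds, then $\Hom(\Pp^1,W)$ is a local complete intersection at $[f]$.
\end{lem}
\begin{proof}
Set $h^i:=h^i(\Pp^1,f^*T_W)$. Since $\deg f^*T_W=0$, we have $h^0-h^1=2n$. The map $f^*T_W\to\Omega^1_{\Pp^1}$ given by $v\mapsto\sigma(v,df)$ is nonzero. So it induces a surjection
$$\rho:H^1(\Pp^1,f^*T_W)\to H^1(\Pp^1,\Omega^1_{\Pp^1})=\Cc.$$

We claim that all obstructions lie in $\ker\rho$. Let $A'\to A$ be a surjection of local Artinian $\Cc$-algebras whose kernel $J$ is killed by the maximal ideal, and let $f_A$ be a deformation of $f$ over $A$. Choose lifts $f_i$ of $f_A$ over $A'$ on a fine enough Stein cover $\{U_i\}$ of $\Pp^1$. The obstruction is the class of the cocycle
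$$v_{ij}:=f_j-f_i\in\Gamma(U_i\cap U_j,f^*T_W)\otimes J.$$
Consider the relative forms $\alpha_i:=f_i^*\lambda\in\Gamma(U_i,\Omega^1_{\Pp^1})\otimes A'$. Modulo $J$ they glue to an element of $H^0(\Pp^1,\Omega^1_{\Pp^1})\otimes A=0$, so they have coefficients in $J$. By Cartan's formula,
$$\alpha_j-\alpha_i=\sigma(v_{ij},df)+d\left(\lambda(v_{ij})\right).$$
The cocycle $\lambda(v_{ij})$ is a coboundary because $H^1(\Pp^1,\Oo_{\Pp^1})=0$. Hence $\sigma(v_{ij},df)$ is a coboundary, which proves the claim.

It follows that the completed local ring of $\Hom(\Pp^1,W)$ at $[f]$ is cut out by at most $h^1-1$ equations in $h^0$ variables (cf.\ \cite[I.2]{Kol96}). This gives both assertions.
\end{proof}

We use the characterization of projective space in the following form.

\begin{thm}[{\cite[Theorem 0.2]{CMSB02}}]\label{thm:cmsb}
Let $P$ be a normal projective variety with a fixed ample line bundle, and $V$ an irreducible component of $\Hom(\Pp^1,P)$. Assume that two general points of $P$ lie on a member of $V$, and that no rational curve through a general point of $P$ has smaller degree than the members of $V$. Then $P$ is a projective space.
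\end{thm}

\subsection{Lagrangian projective spaces}\label{subsec:flop}
Let $W$ be a holomorphic symplectic manifold of dimension $2n\ge4$. Since $\Pp^n$ has no nonzero holomorphic $2$-form, every immersion $\Pp^n\to W$ is Lagrangian, and its normal bundle is $\Omega^1_{\Pp^n}$.

Suppose that $P\cong\Pp^n$ is embedded in $W$. The exceptional divisor of the blow-up $\widehat W\to W$ of $P$ is the incidence divisor in $P\times P^\vee$, with normal bundle $\Oo(-1,-1)$. By \cite{FN71}, it can be contracted onto $P^\vee$ by a proper map $\widehat W\to W^+$ to a complex manifold. This is the \emph{Mukai flop} \cite{Muk84}. We have $W^+\setminus P^\vee=W\setminus P$, and $P^\vee$ has codimension $n\ge2$. So holomorphic forms on $W$ extend to $W^+$, and the symplectic form stays nondegenerate.

The following rigidity statement is well known.

\begin{lem}\label{lem:nbhd}
The germ of $W$ along $P$ is isomorphic to the germ of $T^*\Pp^n$ along the zero section.
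\end{lem}
\begin{proof}
The conormal bundle $T_P$ is ample. By \cite{Gra62,HR64}, it is enough to show that
$$H^1(P,T_P\otimes\Sym^jT_P)=H^1(P,\Omega^1_P\otimes\Sym^jT_P)=0\quad\text{for all }j\ge1.$$
The Euler sequence presents $\Sym^jT_P$ as the quotient of a sum of copies of $\Oo(j)$ by a sum of copies of $\Oo(j-1)$. For $\mathcal{G}=T_P$ or $\Omega^1_P$, Bott's formula gives $H^1(\mathcal{G}(j))=H^2(\mathcal{G}(j-1))=0$, and the lemma follows.
\end{proof}

To flop an immersed projective space, we use a standard topological construction.

\begin{lem}\label{lem:etale}
Let $g:K\to W$ be a locally injective continuous map from a compact metric space to a complex manifold. Then $g$ factors as a topological embedding of $K$ into a complex manifold $\widetilde W$, followed by a local biholomorphism $\widetilde W\to W$.
\end{lem}
\begin{proof}
Fix a metric on $W$. Choose $\epsilon>0$ such that $g(k)\ne g(k')$ whenever $0<d(k,k')\le2\epsilon$. Then choose $\delta>0$ such that $d(g(k),g(k'))>2\delta$ whenever $\epsilon\le d(k,k')\le2\epsilon$. Let $B_k\subseteq W$ be the open ball of radius $\delta$ around $g(k)$. In the disjoint union of the $B_k$, glue $B_k$ to $B_{k'}$ along $B_k\cap B_{k'}$ whenever $d(k,k')<\epsilon$. This is an equivalence relation by the choice of $\delta$. Two balls are glued either along their whole intersection or not at all, so the quotient is Hausdorff. The map sending $k$ to the center of $B_k$ is continuous and injective. We take $\widetilde W$ to be the union of finitely many $B_k$ that cover its image.
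\end{proof}

\section{Ramification in codimension one}\label{sec:ram}
This section proves Theorem \ref{thm:ram} by bounding $R^n\pi_*\Omega^n_X$ from both sides.

\begin{proof}[Proof of Theorem \ref{thm:ram}]
\noindent\textbf{Step 1}. We show that $\dim E_1^{n,n}\le r$ in the spectral sequence \eqref{eq:ss}.

For $s\ge1$, the differential entering $E_s^{n,n}$ comes from $E_s^{n-s,n+s-1}$. This term vanishes by Lemma \ref{lem:van}, since $n+s-1>n-s$. The differential leaving $E_s^{n,n}$ lands in total degree $2n+1$, where all terms vanish by the same lemma. Hence $E_1^{n,n}=E_\infty^{n,n}$ is a subquotient of $H^{2n}(X_y,\Cc)$. As $\dim X_y\le n$, this space has dimension $r$.

\medskip

\noindent\textbf{Step 2}. We show that $\dim E_1^{n,n}\ge\sum_ih^0(P_i,\Oo_{P_i}(R_i))$.

The differential of $\nu_i$ has rank less than $n$ along $R_i$. So the pullback of any local $n$-form on $X$ to the smooth locus of $P_i$ vanishes along $R_i$. It therefore defines a section of the reflexive sheaf $\Oo_{P_i}(K_{P_i}-R_i)$. We obtain a homomorphism of coherent sheaves
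$$\phi:\Omega^n_X\to\bigoplus_{i=1}^r(\nu_i)_*\Oo_{P_i}(K_{P_i}-R_i),$$
which is surjective at the generic point of each $\nu_i(P_i)$. Thus $\operatorname{coker}\phi$ is supported in dimension less than $n$, and $R^n\pi_*\operatorname{coker}\phi=0$. Also $R^{n+1}\pi_*\ker\phi=0$, because all fibers have dimension at most $n$. Hence $\phi$ induces a surjection
$$E_1^{n,n}\to\bigoplus_{i=1}^rH^n\left(P_i,\Oo_{P_i}(K_{P_i}-R_i)\right).$$
By Serre duality in top degree, the $i$-th summand is dual to $H^0(P_i,\Oo_{P_i}(R_i))$.

\medskip

Each $h^0(P_i,\Oo_{P_i}(R_i))$ is at least $1$, so the inequalities of both steps are equalities and each of these numbers equals $1$.
\end{proof}

\section{Central components are immersed}\label{sec:imm}
Throughout Sections \ref{sec:imm} and \ref{sec:emb}, $\pi:X\to Y$ is a symplectic resolution with $Y$ affine and $\dim X=2n\ge4$.

\begin{defn}
A \emph{central component} is an irreducible component $F$ of $\Exc(\pi)$ such that $\pi(F)$ is a point. We denote by $F^\circ$ the dense open set of smooth points of $F$ that lie on no other irreducible component of $\Exc(\pi)$.
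\end{defn}

\begin{thm}\label{thm:imm}
Let $F$ be a central component and $\nu:P\to X$ its normalization. Then $P\cong\Pp^n$ and $\nu$ is an immersion.
\end{thm}

Any nonconstant map $\Pp^1\to X$ has image in $\Exc(\pi)$. So if the image meets $F^\circ$, then it lies in $F$, and the map lifts uniquely to $P$. By Lemma \ref{lem:exact}, Lemma \ref{lem:def} applies to such maps. We identify $F^\circ$ with its preimage in $P$.

The first assertion of Theorem \ref{thm:imm} is due to \cite{CMSB02,Wie03}. We recall the argument.

\begin{lem}\label{lem:norm}
In the setting of Theorem \ref{thm:imm}, we have $P\cong\Pp^n$.
\end{lem}
\begin{proof}
We measure degrees with a fixed $\pi$-ample line bundle. By Theorem \ref{thm:known}(3), there is a least integer $d$ such that the rational curves of degree $d$ in $F$ cover a dense subset. Choose an irreducible component $H$ of $\Hom(\Pp^1,X)$ whose members have degree $d$ and cover a dense subset of $F$. A general member of $H$ meets $F^\circ$. So it lifts to $P$, and $\dim H\ge2n+1$ by Lemma \ref{lem:def}. Hence there is an irreducible component $V$ of $\Hom(\Pp^1,P)$ with $\dim V\ge2n+1$ whose members have degree $d$ and cover a dense subset of $P$.

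No rational curve of degree less than $d$ passes through a general point of $P$. By bend and break \cite[II.5]{Kol96}, the general nonempty fiber of the map
$$V\to P\times P,\qquad f\mapsto(f(0),f(\infty)),$$
has dimension at most one. Therefore $2n+1\le\dim V\le2\dim P+1$. Since $\dim P\le n$, we get $\dim P=n$, and the map is dominant. Now Theorem \ref{thm:cmsb} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imm}]
By Lemma \ref{lem:norm}, $P=\Pp^n$. Let $B\subset P$ be the locus where $\nu$ is not an immersion. Every nonzero effective divisor on $\Pp^n$ has $h^0>1$, so $B$ has codimension at least two by Theorem \ref{thm:ram}.

Let $M$ be the variety of degree one maps $\Pp^1\to P$. It is smooth of dimension $2n+1$. Fix $\iota\in M$ whose image meets $F^\circ$, and let $H$ be the analytic germ of $\Hom(\Pp^1,X)$ at $f:=\nu\circ\iota$. Every point of $P$ lies on such a line, so it suffices to show that $\iota(\Pp^1)\cap B=\emptyset$.

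\medskip

\noindent\textbf{Step 1}. Composition with $\nu$ is an isomorphism of germs $(M,\iota)\to H_{\mathrm{red}}$.

Choose distinct points $u_1,u_2,u_3\in\Pp^1$ with $f(u_j)\in F^\circ$. A map $f'$ close to $f$ sends each $u_j$ to a point of $\Exc(\pi)$ close to $f(u_j)$, hence into $F^\circ$. So $f'$ lifts to $P$. The lift lies in $M$, as $f'$ and $f$ have the same degree. Evaluation at $u_1,u_2,u_3$ identifies $M$ with the variety of triples of distinct collinear points in $P$. Thus the evaluation map $H_{\mathrm{red}}\to(F^\circ)^3$ gives a holomorphic inverse.

\medskip

\noindent\textbf{Step 2}. The germ $H$ is smooth.

By Step 1, $\dim H=2n+1$. So $H$ is a local complete intersection by Lemma \ref{lem:def}, and in particular it has no embedded components. A general $\iota'\in M$ avoids $B$. For $f':=\nu\circ\iota'$ we then have an exact sequence
$$0\to\iota'^*T_P\to f'^*T_X\to\iota'^*\Omega^1_P\to0.$$
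Since $\iota'^*T_P=\Oo(2)\oplus\Oo(1)^{\oplus(n-1)}$, this gives $h^0(f'^*T_X)=2n+1$. Hence $\Hom(\Pp^1,X)$ is smooth at $[f']$. Thus $H$ is generically reduced, and therefore reduced. It is smooth by Step 1.

\medskip

\noindent\textbf{Step 3}. We finish the proof.

By Step 2, $h^0(f^*T_X)=2n+1$. The map $d\nu:\iota^*T_P\to f^*T_X$ is injective as a map of sheaves. Let $\mathcal{S}$ be the saturation of its image. By Riemann-Roch,
$$2n+1\ge h^0(\mathcal{S})\ge n+\deg\mathcal{S}\ge n+\deg\iota^*T_P=2n+1.$$
So $\iota^*T_P=\mathcal{S}$ is a subbundle of $f^*T_X$. This means that $\iota(\Pp^1)\cap B=\emptyset$.
\end{proof}

\section{Central components are embedded}\label{sec:emb}
We now rule out double points. Using a flop to separate components is an idea from the four-dimensional case \cite{WW03}.

\begin{thm}\label{thm:emb}
Every central component is isomorphic to $\Pp^n$, and distinct central components are disjoint.
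\end{thm}

Let $F_1,F_2$ be central components, possibly equal, with normalizations $\nu_i:P_i\to X$. Let $D$ be the set $P_1\times_XP_2$, with the diagonal removed if $F_1=F_2$. By Theorem \ref{thm:imm}, the diagonal is open in the fiber product, so $D$ is projective. We have to show that $D$ is empty.

\begin{lem}\label{lem:finite}
The set $D$ is finite.
\end{lem}
\begin{proof}
Otherwise there is a nonconstant map $(g_1,g_2):C\to D$ from a smooth connected projective curve. Both $g_1$ and $g_2$ are nonconstant, as the $\nu_i$ are finite.

For $t\in C$, let $I_t$ be the ideal in $X$ of the smooth branch obtained as the image of the germ $(P_1,g_1(t))$. This branch differs from the image of $(P_2,g_2(t))$, since each $\nu_i$ is birational onto $F_i$. Hence $\nu_2^*I_t$ vanishes to some finite order $m(t)\ge1$ at $g_2(t)$. Let $m$ be the minimum of $m(t)$ over $C$. Sending a local equation of the first branch to the term of degree $m$ of its pullback to $P_2$ defines a linear map from the conormal space of that branch to $\Sym^m\Omega^1_{P_2}|_{g_2(t)}$. These maps vary holomorphically with $t$. They give a nonzero homomorphism
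$$g_1^*T_{P_1}\to\Sym^mg_2^*\Omega^1_{P_2}.$$
The source is globally generated. The target embeds in a sum of copies of $g_2^*\Oo(-m)$, so it has no nonzero section. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
Suppose that $(x_1,x_2)\in D$. Then $F_1$ and $F_2$ lie in the same fiber. By Lemma \ref{lem:exact}, $\sigma=d\lambda$ on a neighborhood $W$ of this fiber.

\medskip

\noindent\textbf{Step 1}. We separate the two branches and flop the first.

Let $K$ be obtained from the disjoint union of $P_1$ and $P_2$ by identifying $x_1$ and $x_2$ to a point $x$. The map $K\to W$ is locally injective by Theorem \ref{thm:imm} and Lemma \ref{lem:finite}. By Lemma \ref{lem:etale}, there is a local biholomorphism $\widetilde W\to W$ such that $P_1$ and $P_2$ are submanifolds of $\widetilde W$ with $P_1\cap P_2=\{x\}$.

Let $\widetilde W\leftarrow\widehat W\to W^+$ be the Mukai flop of $P_1$, and $G\subset\widehat W$ the exceptional divisor. By \S\ref{subsec:flop}, $W^+$ has an exact holomorphic symplectic form. Let $\widehat P_2\subset\widehat W$ be the strict transform of $P_2$, and $P_2^+\subset W^+$ its image. The set $\widehat P_2\cap G$ lies in the fiber of $G\to P_1$ over $x$, and this fiber maps injectively to $P_1^\vee$. Hence $\widehat P_2\to P_2^+$ is a homeomorphism of compact analytic sets.

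Choose a line in $P_2$ that passes through $x$ and meets $F_2^\circ$, and let $f:\Pp^1\to W^+$ parametrize its strict transform. By Lemma \ref{lem:def},
\begin{equation}\label{eq:dim}
\dim_{[f]}\Hom(\Pp^1,W^+)\ge2n+1.
\end{equation}

\medskip

\noindent\textbf{Step 2}. Every map $f'$ close to $f$ parametrizes the strict transform of a line in $P_2$ through $x$.

The image of $f'$ is not contained in $P_1^\vee$, so $f'$ lifts to a holomorphic map $\hat f':\Pp^1\to\widehat W$. The induced map $\Pp^1\to X$ is nonconstant, so its image lies in $\Exc(\pi)$. Near a point of $F_2^\circ\subset P_2$, the preimage of $\Exc(\pi)$ in $\widetilde W$ is $P_2$. Thus $f'$ maps a small disc into $P_2^+$, and therefore $f'(\Pp^1)\subseteq P_2^+$.

Since $\widehat P_2\to P_2^+$ is a homeomorphism, $\hat f':\Pp^1\to\widehat P_2$ depends continuously on $f'$. So the degree on $\hat f'$ of any line bundle is the same as on $\hat f$. Applied to the pullback of $\Oo_{P_2}(1)$, this shows that the induced map $\Pp^1\to P_2$ has degree one. Applied to $\Oo(G)$, which has positive degree on $\hat f$, it shows that the image of $\hat f'$ meets $G$. So the line passes through $x$.

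\medskip

\noindent\textbf{Step 3}. We count dimensions.

Choose three distinct points of $\Pp^1$ that $f$ maps into $F_2^\circ$. By Step 2, evaluation at these points is an injective holomorphic map from a neighborhood of $[f]$ in $\Hom(\Pp^1,W^+)_{\mathrm{red}}$ to the set of triples in $P_2\setminus\{x\}$ that lie on a common line through $x$. This set has dimension $(n-1)+3$. By \eqref{eq:dim}, we get $2n+1\le n+2$, which contradicts $n\ge2$.

Thus $D$ is empty. So each $\nu_i$ is an injective immersion, and distinct central components do not meet.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
It remains to reduce to central components. We use the following analytic form of Kaledin's product decomposition \cite{Kal06}.

\begin{lem}\label{lem:slice}
Let $\pi:X\to Y$ be a symplectic resolution, $S$ a symplectic leaf of dimension $s$, and $y\in S$. After replacing $Y$ by an affine neighborhood of $y$, there is a smooth closed symplectic subvariety $X'\subseteq X$ of codimension $s$ with the following properties.
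\begin{enumerate}
\item $X'\cap\pi^{-1}(S)=X_y$.
\item There are an analytic neighborhood $W'$ of $X_y$ in $X'$, a polydisc $\Delta\subseteq\Cc^s$, and an open embedding $\Phi:W'\times\Delta\to X$ extending the inclusion of $W'$, such that
$$\Phi^{-1}(E)=(E\cap W')\times\Delta$$
for every irreducible component $E$ of $\Exc(\pi)$.
\item The Stein factorization $\pi':X'\to Y'$ of $\pi|_{X'}$ is a symplectic resolution with $Y'$ affine and $\Exc(\pi')=\Exc(\pi)\cap X'$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose regular functions $h_1,\dots,h_s$ on $Y$ that restrict to local coordinates on $S$ centered at $y$. By Theorem \ref{thm:known}(2), after shrinking $Y$ the matrix of Poisson brackets $(\{h_i,h_j\})$ is invertible, and $y$ is the only common zero of the $h_i$ on $S$. Suitable combinations $\xi_1,\dots,\xi_s$ of the Hamiltonian vector fields of the $h_i$ on $X$ then satisfy $\xi_i(h_j)=\delta_{ij}$. So the common zero locus of the $h_i$ in $X$ is smooth of codimension $s$. Its tangent spaces are the $\sigma$-orthogonal complements of the span of the $\xi_i$, on which $\sigma$ is nondegenerate, so it is symplectic. Let $X'$ be its connected component containing $X_y$. Then (1) holds.

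Since $X_y$ is compact, the flows $\phi_i^t$ of the $\xi_i$ are defined near $X_y$ for small $t$. The map
$$\Phi(x,t_1,\dots,t_s):=\phi_1^{t_1}\circ\dots\circ\phi_s^{t_s}(x)$$
satisfies $h_i\circ\Phi=t_i$, and it is an open embedding for small $W'$ and $\Delta$. The flows carry positive-dimensional fibers near $X_y$ to positive-dimensional compact connected analytic sets, which lie in $\Exc(\pi)$ because $Y$ is affine. So the $\xi_i$ are tangent to $\Exc(\pi)$ near $X_y$, and hence to each of its irreducible components. This proves (2).

By (2), $\Exc(\pi)$ does not contain $X'$. So $\pi|_{X'}$ is generically finite and $\pi'$ is birational. As $X'$ is a union of fibers of $\pi$, (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ be the leaf containing the generic point of $\pi(E)$, and let $y\in\pi(E)\cap S$. After shrinking $Y$ around $y$, we may assume that $\pi(E)\subseteq S$ and apply Lemma \ref{lem:slice}. Then $E\cap X'=E\cap X_y$ is compact.

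By Lemma \ref{lem:slice}(2) and (3), every irreducible component $F$ of $E\cap X_y$ is an irreducible component of $\Exc(\pi')$, of codimension $c$ in $X'$. In particular $\dim F>0$, so $\dim X'=2n$ for some $n\ge2$, and $F$ is a central component of $\pi'$. By Theorem \ref{thm:emb}, these components are pairwise disjoint copies of $\Pp^n$. Hence $c=n$, and $S$ has codimension $2c$.

The fibers of $E$ over $\pi(E)\cap S$ have dimension $c$. So $\dim\pi(E)=\dim X-2c=\dim S$, and $\pi(E)$ is the closure of $S$. The argument above therefore applies to every $y\in S$, which proves (1). Finally, (2) follows from Lemmas \ref{lem:nbhd} and \ref{lem:slice}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sing}]
Let $y\in S$. After shrinking $Y$, we may assume that $\Sing Y=S$ and apply Lemma \ref{lem:slice}. Then $\dim X'=2c\ge4$ and $\Exc(\pi')=X_y$. Since $X_y$ is connected, Theorem \ref{thm:emb} gives $X_y\cong\Pp^c$. By Lemmas \ref{lem:nbhd} and \ref{lem:slice}(2), the germ of $X$ along $X_y$ is that of $T^*\Pp^c\times\Cc^{\dim S}$ along $\Pp^c\times\{0\}$. This germ determines $\pi$ near $y$, because the analytic local ring of $Y$ at $y$ is the ring of holomorphic functions on it.
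\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flop}]
By \cite{Kaw08}, a birational map between minimal models is a composition of flops. By \cite{Nam06}, a flop of a smooth projective symplectic variety is again smooth. So it suffices to consider one flop $X_i\to Y_i\leftarrow X_{i+1}$.

The contraction $X_i\to Y_i$ is a small symplectic resolution, so $\Sing Y_i$ contains no leaf of codimension two. Hence Corollary \ref{cor:sing} applies along the union of the leaves that are open in $\Sing Y_i$, which is dense in $\Sing Y_i$. Let $A$ be the strict transform on $X_i$ of an ample divisor on $X_{i+1}$. In the local model $\mu_c\times\mathrm{id}$, the divisor $A$ has negative degree on the lines of $\Pp^c$. So its strict transform on the Mukai flop is relatively ample. The relative ample model of $A$ is unique and its formation is local on $Y_i$. Therefore $X_{i+1}$ agrees with the Mukai flop there.
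\end{proof}

\end{document}
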